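\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\id{\operatorname{id}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\End{\operatorname{End}}
\newcommand\eps{\varepsilon}
\newcommand\cS{\mathcal S}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\uq{{\bf u}_q(\mathfrak{sl}_2)}

\begin{document}

\title{The classification of Hopf algebras of dimension $p^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hopf algebra of dimension $p^3$ over an algebraically
closed field of characteristic zero is semisimple, pointed, or dual to a
pointed Hopf algebra. This settles a conjecture of Garc\'\i a and
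completes the classification in dimension $p^3$. In particular, for odd
$p$ the quasitriangular ones are the group algebras and the
Frobenius--Lusztig kernels. As a first step we show that, in any Hopf
algebra of odd dimension, the square of the antipode has odd order. Hence
every quasitriangular Hopf algebra of odd dimension is ribbon.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero
and $p$ is an odd prime. The non-semisimple Hopf algebras of dimension
$p^2$ are the Taft algebras $T(q)$, with $q$ a primitive $p$-th root of
unity \cite{Ng1}. This paper deals with the next power of $p$; for
dimension $8$ see \cite{Wi, St}. By a theorem of Masuoka \cite{Mk}, the
semisimple Hopf algebras of dimension $p^3$ are:
\begin{enumerate}
\item[(a)] the algebras of the three abelian groups of order $p^3$;
\item[(b)] the algebras of the two other groups of order $p^3$, and
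their duals;
\item[(c)] $p+1$ further Hopf algebras, all self-dual.
\end{enumerate}
The pointed non-semisimple ones were found in \cite{AS, CD, SvO}. We use
the labels of \cite{G}. Below, $q$ is a primitive $p$-th root of unity,
$g$ is group-like, and $\Delta(x)=x\otimes g+1\otimes x$ except in (e).
\begin{enumerate}
\item[(d)] $T(q)\otimes k[\ZZ/(p)]$.
\item[(e)] $\widetilde{T(q)}$, with relations $g^{p^2}=1$, $x^p=0$,
$gx=\xi xg$, where $\xi^p=q$, and with
$\Delta(x)=x\otimes g^p+1\otimes x$.
\item[(f)] $\widehat{T(q)}$, with relations $g^{p^2}=1$, $x^p=0$,
$gx=qxg$.
\item[(g)] ${\bf r}(q)$, with relations $g^{p^2}=1$, $x^p=1-g^p$,
$gx=qxg$.
\item[(h)] $\uq$, with relations $g^p=1$, $x^p=y^p=0$, $gx=q^2xg$,
$gy=q^{-2}yg$, $xy-yx=g-g^{-1}$, and with
$\Delta(y)=y\otimes1+g^{-1}\otimes y$.
\item[(i)] ${\bf h}(q,j)$ for $0<j<p$, with relations $g^p=1$,
$x^p=y^p=0$, $gx=qxg$, $gy=q^jyg$, $xy=yx$, and with
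$\Delta(y)=y\otimes1+g^j\otimes y$.
\end{enumerate}
The duals of (d), (e), (f) and (i) are again pointed. The two remaining
families give
\begin{enumerate}
\item[(j)] $\uq^*$;
\item[(k)] ${\bf r}(q)^*$.
\end{enumerate}

Garc\'\i a \cite{G} conjectured that this list is complete. He showed
that a counterexample, which he called \emph{strange}, has no proper
non-trivial normal Hopf subalgebra, and that it and its dual have at most
$p$ group-like elements each. He also proved that a quasitriangular Hopf
algebra of dimension $p^3$ is a group algebra, or $\uq$, or is strange
with antipode of order $4p$. Beattie and Garc\'\i a \cite{BG} later proved
the conjecture for $p=3$. To our knowledge it has remained open for every
$p\geq5$; see the account in \cite[Section 1]{ZLY}.

\smallbreak
In Theorem \ref{main} we prove the conjecture for all $p$:
\begin{quote}
\emph{Every Hopf algebra of dimension $p^3$ is isomorphic to one of}
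(a), \dots, (k).
\end{quote}
The exceptional case in the quasitriangular theorem of \cite{G} therefore
does not occur (Theorem \ref{qt}).

\smallbreak
The proof has two parts. The first, in Section \ref{antipode}, applies to
all odd dimensions (Theorem \ref{odd}):
\begin{quote}
\emph{If $n=\dim H$ is odd, then $\cS^{2n}=\id$.}
\end{quote}
Radford's formula gives only $\cS^{4n}=\id$. We remove the extra factor
$2$ by letting a rotation act on the invariants of $H^{\otimes 2^j}$ and
passing to a $2$-adic limit. Such rotations are familiar from the theory
of Frobenius--Schur indicators \cite{KSZ, NS}, and congruences for their
traces are used in \cite{KSZ, GLL}. The closest earlier result we know is
a criterion of Etingof, Gelaki, Nikshych and Ostrik
\cite[Thm. C]{EGNO}: a unimodular finite tensor category of odd integer
dimension $n$ is pivotal if its center has a simple projective object of
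dimension prime to $n$. For representation categories of Hopf algebras,
Corollary \ref{pivotal} removes the hypothesis on the center.

\smallbreak
The second part, in Section \ref{cube}, is a count in the Grothendieck
ring. As in the work of Etingof--Gelaki \cite{EG} and Ng \cite{Ng2} on
dimension $pq$, we sort the simple modules into orbits under the
one-dimensional ones. We then bound the traces of multiplication operators
by means of a congruence. This kind of bound is due to Zhen, Liu and Yu
\cite{ZLY}, who used it to show that Hopf algebras of dimension $pq$ are
semisimple. Our version is also modelled on the results of Hanaki and Uno
on association schemes \cite{Ha, HU}. In dimension $p^3$ the bound does not
give a contradiction at once. Instead it turns out to be an equality, and
most of our work is the analysis of that equality.

\subsection{Conventions and Preliminaries}\label{conv}
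Hopf algebras and modules are finite-dimensional, and modules are left
modules. We write $\cS$ for the antipode and
$\Delta(h)=h_{(1)}\otimes h_{(2)}$. For $\beta\in H^*$ we put
$\beta\rightharpoonup h=h_{(1)}\beta(h_{(2)})$ and
$h\leftharpoonup\beta=\beta(h_{(1)})h_{(2)}$. The group $G(H^*)$ is
identified with the set of one-dimensional $H$-modules. Thus $H^*$ is
pointed exactly when every simple $H$-module has dimension one.

The Nichols--Zoeller theorem \cite{NZ} says that if $B\subseteq H$ is a
Hopf subalgebra, then every $(H,B)$-Hopf module is free over $B$; in
particular $\dim B$ divides $\dim H$. By Larson and Radford
\cite{LR1, LR2}, $H$ is semisimple if and only if $H^*$ is, if and only if
$\cS^2=\id$. If $g\in G(H)$ and $\gamma\in G(H^*)$ are the modular
elements, Radford's formula \cite{R1} reads
\begin{equation}\label{radford}
\cS^4(h)=g(\gamma\rightharpoonup h\leftharpoonup\gamma^{-1})g^{-1}.
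\end{equation}
The two conjugations in \eqref{radford} commute, so $\cS^{4\dim H}=\id$.
The double dual $V^{**}$ of a module $V$ is its twist by $\cS^2$, so
\eqref{radford} also gives
$V^{****}\simeq\gamma^{-1}\otimes V\otimes\gamma$.

We use the following standard facts on modules; see \cite{Lo}. Projective
modules are injective, and the tensor product of a projective module with
any module is projective. The module $H\otimes X$ is free of rank
$\dim X$. Let $P(V)$ be the projective cover of a simple module $V$, and
let $[X:V]$ be the multiplicity of $V$ as a composition factor of $X$.
Then
\begin{equation}\label{regular}
[H:V]=\dim P(V),\qquad \dim H=\sum_{V\text{ simple}}\dim V\dim P(V).
\end{equation}
The projective module $V^*\otimes P(V)$ maps onto $k$, so it has $P(k)$ as
a direct summand. Hence
\begin{equation}\label{cover}
\dim P(k)\leq\dim V\dim P(V).
\end{equation}
The socle of $P(V)$ is the twist of $V$ by a Nakayama automorphism of $H$
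or by its inverse. By \cite[Thm. 3]{R2}, this automorphism can be taken in
the group generated by $\cS^2$ and $h\mapsto h\leftharpoonup\gamma$.

Finally, $K(H)$ denotes the Grothendieck ring of $H$-modules. Taking
characters, we view it as a subring of $H^*$, and we use the same letter
for a module and its class. The algebra map $d:H^*\to k$, $d(f)=f(1)$,
sends a module to its dimension. Left multiplication by $f$ on $H^*$ is
written $L_f$.

\section{The antipode in odd dimension}\label{antipode}

For $\ell\geq2$, give $H^{\otimes\ell}$ the diagonal action and let
\[
I_\ell=\{z\in H^{\otimes\ell}: hz=\eps(h)z\text{ for all }h\in H\}.
\]
Define a linear operator $E$ on $H^{\otimes\ell}$ by
\[
E(x_1\otimes\cdots\otimes x_\ell)
=x_2\otimes\cdots\otimes x_\ell\otimes\cS^{-2}(x_1).
\]
Clearly $E^\ell=(\cS^{-2})^{\otimes\ell}$.

\begin{lemma}\label{rotation}
Let $\Lambda\in H$ be a non-zero left integral.
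\begin{enumerate}
\item[(a)] $E(I_\ell)\subseteq I_\ell$.
\item[(b)] If $\tau$ is a Hopf algebra automorphism of $H$ and
$\tau(\Lambda)=\delta\Lambda$, then $\tau^{\otimes\ell}$ preserves
$I_\ell$, and its trace there is $\delta(\Tr\tau)^{\ell-1}$. In particular,
$\dim I_\ell=(\dim H)^{\ell-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y=H^{\otimes(\ell-1)}$.

(a) Let $z=\sum_i x_i\otimes y_i\in H\otimes Y$ be invariant. For
$h\in H$,
\[
\sum_i x_i\otimes hy_i
=\sum_i\cS(h_{(1)})h_{(2)}x_i\otimes h_{(3)}y_i
=\sum_i\cS(h)x_i\otimes y_i .
\]
Therefore
\begin{align*}
hE(z)&=\sum_i h_{(1)}y_i\otimes h_{(2)}\cS^{-2}(x_i)\\
&=\sum_i y_i\otimes h_{(2)}\cS^{-1}(h_{(1)})\cS^{-2}(x_i)=\eps(h)E(z).
\end{align*}

(b) The map $x\otimes y\mapsto x_{(1)}\otimes x_{(2)}y$ is an isomorphism
from $H\otimes Y$, with $H$ acting on the first factor only, onto the
diagonal module $H\otimes Y$. It commutes with $\tau^{\otimes\ell}$, and it
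carries $k\Lambda\otimes Y$ onto $I_\ell$.
\end{proof}

\begin{theorem}\label{odd}
Let $H$ be a Hopf algebra of odd dimension $n$. Then $\cS^{2n}=\id$.
\end{theorem}

\begin{proof}
The structure constants of $H$ in a fixed basis generate a finitely
generated subfield $k_0$ of $k$. We replace $H$ by its form over $k_0$ and
work over $k_0$ for the rest of the proof.

The Hopf algebra automorphism $\tau=\cS^{2n}$ satisfies $\tau^2=\id$. So
$t=\Tr\tau$ is an odd integer, and $\tau(\Lambda)=\delta\Lambda$ with
$\delta=\pm1$.

Let $\ell\geq2$ be a power of $2$, and let $I_\ell^-$ be the
$(-1)$-eigenspace of $\tau^{\otimes\ell}$ in $I_\ell$. By Lemma
\ref{rotation} (b),
\[
2\dim I_\ell^-=n^{\ell-1}-\delta t^{\ell-1}.
\]
By Lemma \ref{rotation} (a), the operator $E^n$ acts on $I_\ell$, and its
$\ell$-th power is $\tau^{\otimes\ell}$. It therefore preserves $I_\ell^-$
and is annihilated there by $T^\ell+1$. Every irreducible factor of this
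polynomial over $k_0$ has degree
\[
f_\ell=[k_0(\zeta_{2\ell}):k_0],
\]
where $\zeta_{2\ell}$ is a primitive $2\ell$-th root of unity. Hence
$f_\ell$ divides $\dim I_\ell^-$.

Now $f_\ell$ divides $\ell$, and $n^\ell\equiv t^\ell\equiv1\pmod{2\ell}$
because $n$ and $t$ are odd. Thus
\[
0\equiv 2nt\dim I_\ell^-=tn^\ell-\delta nt^\ell\equiv t-\delta n
\pmod{f_\ell}.
\]
The numbers $f_\ell$ are unbounded. Otherwise the tower
$k_0(\zeta_{2\ell})$ would stabilize, and a finitely generated field would
contain infinitely many roots of unity. It follows that $t=\delta n$, that
is, $\tau=\delta\id$. Since $\tau(1)=1$, we get $\tau=\id$.
\end{proof}

\begin{corollary}\label{pivotal}
If $n=\dim H$ is odd, then $\cS^2=(\cS^4)^{(n+1)/2}$. If moreover $H$ is
unimodular, then $\cS^2$ is conjugation by the group-like element
$g^{(n+1)/2}$. \qed
\end{corollary}

\begin{remark}
The proof of Theorem \ref{odd} works over any field of characteristic
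different from $2$. One only has to read the trace of an involution as the
difference of the dimensions of its two eigenspaces.
\end{remark}

\section{Hopf algebras of dimension $p^3$}\label{cube}

\subsection{General results}
In view of Theorem \ref{odd}, the next lemma is a case of
\cite[Cor. 1.5]{CN}. We recall the argument.

\begin{lemma}\label{divisible}
Let $H$ be a non-semisimple Hopf algebra whose dimension $n$ is a power of
$p$, and let $V$ be a simple module with $V^{**}\simeq V$. Then $p$ divides
$\dim P(V)$.
\end{lemma}

\begin{proof}
Put $P=P(V)$. As $P\simeq P^{**}$, there is a linear bijection $\varphi$ of
$P$ with $\varphi(hx)=\cS^2(h)\varphi(x)$. The composite
\[
k\to P\otimes P^*\xrightarrow{\varphi\otimes\id}P^{**}\otimes P^*\to k
\]
is multiplication by $\Tr\varphi$. It is zero because $k$ is not
projective.

By Theorem \ref{odd}, $\varphi^n$ lies in the local algebra $\End_H(P)$,
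so it has a single eigenvalue. After rescaling $\varphi$, all its
eigenvalues are $n$-th roots of unity. Reducing $\Tr\varphi=0$ modulo the
prime above $p$ in $\ZZ[\zeta_n]$, we obtain $p\mid\dim P$.
\end{proof}

\begin{lemma}[{\cite[Lemma 2.1]{ZLY}}]\label{trace}
For every $x\in K(H)$, the trace of $L_x$ on $H^*$ is an integer multiple
of $n=\dim H$.
\end{lemma}

\begin{proof}
Let $\chi\in H^{**}=H$ be the character of the regular $H^*$-module. Since
$H^*\otimes H^*$ is free of rank $n$, the element $\chi/n$ is idempotent.
For an $H$-module $X$, the trace of $L_X$ equals the trace of $\chi$ on
$X$. This is $n$ times the rank of $\chi/n$ on $X$.
\end{proof}

The following statement plays the role of \cite[Lemma 3.4]{ZLY}, with a
prime power in place of a prime; compare also \cite{Ha}.

\begin{lemma}\label{local}
Let $B$ be a subring of $H^*$, finitely generated as an abelian group,
whose identity element $e$ may differ from $\eps$. Suppose that
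$d(B)\subseteq\ZZ$, that $d(e)=1$, that $M=\dim eH^*$ is a power of $p$,
and that $\Tr L_x\in M\ZZ$ for all $x\in B$. Then, for every $x\in B$:
\begin{enumerate}
\item[(a)] $x^M\equiv d(x)e\pmod{pB}$;
\item[(b)] if a unital $B$-module is an $\FF_p$-vector space of finite
dimension $s$, then the trace of $x$ on it is $s\,d(x)$ modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=x-d(x)e$. Both claims follow once we know that $y^M\in pB$.

Let $F(T)$ be the characteristic polynomial of $L_y$ on $eH^*$. Its roots
are algebraic integers, because $y$ is integral over $\ZZ$. As $L_y$
vanishes on $(\eps-e)H^*$, the sum of their $j$-th powers is
$\Tr L_{y^j}\in M\ZZ$ for all $j\geq1$. By Newton's identities,
$F\in\ZZ[T]$. Moreover $F(0)=0$, since $d$ vanishes on $yH^*$ but not on
$e$.

Take the roots of $F$ in a finite extension of $\QQ_p$, with residue field
of order $Q$. Let $u$ be the number of roots that are units, counted with
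multiplicity; then $u<M$. As $j\to\infty$, the sum of the $(Q-1)p^j$-th
powers of the roots tends $p$-adically to $u$. So $u\in M\ZZ_p$, which
forces $u=0$. Hence $F\equiv T^M\pmod p$, and $F(y)=0$ gives $y^M\in pB$.
\end{proof}

By Lemma \ref{trace}, if $\dim H$ is a power of $p$, then Lemma
\ref{local} applies to $B=K(H)$ with $M=\dim H$.

\subsection{The case $|G(H^*)|=p$}\label{orderp}
In this subsection $H$ is a non-semisimple Hopf algebra of dimension
$p^3$, and $G=G(H^*)=\langle\alpha\rangle$ has order $p$. Nothing is
assumed about $G(H)$. We write $K=K(H)$.

\begin{lemma}\label{orbits}
Let $V$ be a simple module. Then $\alpha\otimes V\simeq V\otimes\alpha$,
$V^{**}\simeq V$, and $p\mid\dim P(V)$. If $\alpha\otimes V\simeq V$, then
also $p\mid\dim V$.
\end{lemma}

\begin{proof}
We begin with an observation on $K$.

\smallbreak\noindent{\bf Claim.} If $x\in K$ satisfies
$\alpha^ax=x\alpha^b$ with $a\not\equiv b\pmod p$, then $p\mid d(x)$.

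\smallbreak
Put $M=p^3$, so that $x^M\equiv d(x)\pmod{pK}$ by Lemma \ref{local}. If
$b\equiv0$, then $\alpha^ax^M=x^M$, so $d(x)(\alpha^a-1)\in pK$. If
$b\not\equiv0$, then $x\alpha=\alpha^jx$ for some $j\not\equiv1$. Hence
$x^M\alpha=\alpha^{j^M}x^M=\alpha^jx^M$, so
$d(x)(\alpha-\alpha^j)\in pK$. The claim follows, because distinct powers
of $\alpha$ are distinct elements of the basis of simple modules.

\smallbreak
Let $G\times G$ act on the classes of simple modules by
$(\beta,\beta')\cdot V=\beta\otimes V\otimes\beta'^{-1}$. We may assume
that $\dim V>1$. If $\Omega$ is the orbit of $V$, then \eqref{regular}
gives
\begin{equation}\label{orbitbound}
|\Omega|\dim V\dim P(V)<p^3 .
\end{equation}
By \eqref{cover} and Lemma \ref{divisible},
$\dim V\dim P(V)\geq\dim P(k)\geq p$. So $|\Omega|<p^2$, and the stabilizer
of $V$ is not trivial.

Suppose that the stabilizer contains some $(\alpha^a,\alpha^b)$ with
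$a\not\equiv b$. The claim, applied to $V$ and to $P(V)$, shows that $p$
divides both dimensions. Then \eqref{orbitbound} forces $|\Omega|=1$.
Consequently the stabilizer is either the diagonal or all of $G\times G$,
and in the second case $p\mid\dim V$.

In both cases $\alpha\otimes V\simeq V\otimes\alpha$. Thus
$V^{****}\simeq V$, and $V^{**}\simeq V$ by Corollary \ref{pivotal}. Lemma
\ref{divisible} now gives $p\mid\dim P(V)$.
\end{proof}

So $\alpha$ is central in $K$, and the $G$-orbits of simple modules have
size $p$ or $1$. Let $U_0=k,U_1,\dots,U_m$ represent the orbits of size
$p$, and let $W_1,\dots,W_w$ be the simple modules fixed by $\alpha$. By
Lemma \ref{orbits} we can write
\begin{align*}
\dim U_i&=d_i,&\dim P(U_i)&=ph_i,\\
\dim W_j&=pa_j,&\dim P(W_j)&=pb_j,
\end{align*}
with positive integers $d_i,h_i,a_j,b_j$. Here $d_0=1$, and $d_i\geq2$ for
$i\geq1$. Equation \eqref{regular} becomes
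\begin{equation}\label{count}
p=\sum_{i=0}^m d_ih_i+\sum_{j=1}^w a_jb_j .
\end{equation}

For a module $X$, let $t_i(X)$ be the number of composition factors of
$X\otimes U_i$ that lie in the orbit of $U_i$. Comparing dimensions gives
$0\leq t_i(X)\leq\dim X$. Put $t=t_0+\dots+t_m$. This is an additive
function on $K$, and $t(\alpha x)=t(x)$.

\begin{lemma}\label{tight}
\begin{enumerate}
\item[(a)] $t(x)\equiv(m+1)d(x)\pmod p$ for all $x\in K$.
\item[(b)] For $i\geq1$ we have $h_i=1$ and $t(U_i)=(m+1)d_i-p$.
\item[(c)] For $i\geq1$ and all $j$, every composition factor of
$W_j\otimes U_i$ lies in the orbit of $U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathfrak a=pK+(\alpha-1)K+\sum_j\ZZ W_j$. For $x\in K$, the
element $xW_j$ is fixed by $\alpha$. It is therefore an integral
combination of $W_1,\dots,W_w$ and of the sums $\sum_{\beta\in G}\beta U_i$,
all of which lie in $\mathfrak a$. So $\mathfrak a$ is a left ideal. The
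quotient $K/\mathfrak a$ has $\FF_p$-basis $U_0,\dots,U_m$, and the trace
of $x$ on it is $t(x)$. Now apply Lemma \ref{local} (b).

(b), (c) By (a), the function
\[
y(x)=\frac{(m+1)d(x)-t(x)}{p}
\]
takes integer values on $K$. It is constant on orbits and vanishes on $G$.
If $V$ is simple and $\dim V>1$, then $t_0(V)=0$, so $y(V)\geq\dim V/p$.
Hence
\begin{equation}\label{lower}
y(U_i)\geq1\quad(i\geq1),\qquad y(W_j)\geq a_j .
\end{equation}

We compute $y(H)$ in two ways. Since $H\otimes U_i$ is free of rank $d_i$,
\eqref{regular} gives $t_i(H)=p^2d_ih_i$. By \eqref{count},
\[
y(H)=(m+1)p^2-p\sum_{i=0}^md_ih_i=mp^2+p\sum_{j=1}^wa_jb_j .
\]
On the other hand, summing over the composition factors of $H$,
\[
y(H)=p^2\sum_{i=1}^mh_i\,y(U_i)+p\sum_{j=1}^wb_j\,y(W_j).
\]
Together with \eqref{lower}, this forces $h_i=y(U_i)=1$ for $i\geq1$, and
$y(W_j)=a_j$ for all $j$. The first equalities are (b). The last one says
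that $t_i(W_j)=\dim W_j$ for every $i\geq1$, which is (c).
\end{proof}

\begin{lemma}\label{notboth}
Either $m=0$ or $w=0$.
\end{lemma}

\begin{proof}
Suppose that $m,w\geq1$. Let $\mathcal X$ be the class of modules $X$ for
which all composition factors of $X\otimes U_1$ lie in the orbit of $U_1$.
It is closed under subquotients and, since $\alpha$ is central in $K$,
under tensor products. It contains $G$, and it contains $W_1$ by Lemma
\ref{tight} (c).

The matrix coefficients of the modules in $\mathcal X$ span a
sub-bialgebra of $H^*$, hence a Hopf subalgebra. Its dimension is at least
$p+(\dim W_1)^2>p^2$, so it is all of $H^*$. Every simple module is then a
subquotient of a member of $\mathcal X$, and so belongs to $\mathcal X$.
But $U_1^*\notin\mathcal X$, because $U_1^*\otimes U_1$ maps onto $k$.
\end{proof}

\begin{proposition}\label{nofree}
We have $m=0$.
\end{proposition}

\begin{proof}
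Suppose that $m\geq1$, so that $w=0$. The ring $A=K/(\alpha-1)K$ is a free
abelian group on the images $u_0=1,u_1,\dots,u_m$ of the $U_i$. Both $d$
and $t$ factor through $A$, and $t$ is the trace of the left regular
representation of $A$.

Let $\pi_i\in A$ be the image of $P(U_i)$, and put
\[
r=h_0+u_1+\dots+u_m .
\]
By \eqref{regular} and Lemma \ref{tight} (b), the image of $H$ in $A$ is
$p^2r$. Since $H$ is the direct sum of the modules $P(V)^{\dim V}$, this
image also equals $p\sum_id_i\pi_i$. Thus
\begin{equation}\label{r}
\sum_{i=0}^md_i\pi_i=pr,\qquad d(r)=p,\qquad rx=d(x)r\quad(x\in A).
\end{equation}
In particular, left multiplication by $r$ has rank one and $t(r)=p$.

\smallbreak\noindent{\bf Claim 1.} $t(P)=\dim P$ for every projective
module $P$.

\smallbreak
By Lemma \ref{tight} (a), $p$ divides each $t(\pi_i)$. Also
$t(\pi_i)\geq t(u_i)>0$. This is clear for $i=0$. For $i\geq1$, the
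non-negative integer $t(u_i)=(m+1)d_i-p$ is not zero, since $p$ is prime
and $m+1,d_i\geq2$. So $t(\pi_i)=pc_i$ with integers $c_i\geq1$.

From \eqref{r} and \eqref{count} we get
$\sum_id_ic_i=p=h_0+\sum_{i\geq1}d_i$, that is,
\[
\sum_{i=1}^md_i(c_i-1)=h_0-c_0<h_0 .
\]
But \eqref{cover} gives $h_0\leq d_i$ for every $i\geq1$. Hence $c_i=1$ for
$i\geq1$, and $c_0=h_0$. This proves Claim 1.

\smallbreak\noindent{\bf Claim 2.} The algebra $A_\QQ=A\otimes\QQ$ is
semisimple.

\smallbreak
Let $\bar A$ be the image of $A$ in the quotient of $A_\QQ$ by its
Jacobson radical. Let $s$ be the rank of $\bar A$ and $\bar t$ the trace of
its left regular representation. Lemma \ref{local} (b), applied to the
$K$-module $\bar A/p\bar A$, gives $\bar t(x)\equiv s\,d(x)\pmod p$. As
$d(r)\neq0$, the image of $r$ in $\bar A$ is not zero, so $\bar t(r)=p$ by
\eqref{r}.

Fix $i\geq1$. Multiplication by $u_i$ on $A$ is given by a non-negative
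matrix, of which $(d_0,\dots,d_m)$ is a left eigenvector with eigenvalue
$d_i$. Its complex eigenvalues therefore have absolute value at most
$d_i$. They are not all equal to $d_i$, because $t(u_i)<(m+1)d_i$. The
element $u_i$ has the same set of eigenvalues on $\bar A$ as on $A$. It
follows that $\bar t(u_i)<sd_i$, and the congruence improves this to
$\bar t(u_i)\leq sd_i-p$. Summing over $i$,
\[
p=\bar t(r)\leq sh_0+\sum_{i=1}^m(sd_i-p)=(s-m)p .
\]
So $s\geq m+1$, which proves Claim 2.

\smallbreak
For every module $X$, the module $P(U_1)\otimes X$ is projective of
dimension $p\dim X$. By Claim 1 and \eqref{r}, we have
$t((\pi_1-r)x)=0$ for all $x\in A$. By Claim 2 the trace form of $A_\QQ$ is
non-degenerate, so $\pi_1=r$. Thus $P(U_1)$ has exactly one composition
factor in the orbit of $U_1$.

However, $P(U_1)$ is not simple, since $d_1<p$. Its top is $U_1$. Its socle
also lies in the orbit of $U_1$, by Lemma \ref{orbits} and the description
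of the socle in Subsection \ref{conv}. This gives two such factors, a
contradiction.
\end{proof}

It remains to study the modules $W_j$. They do occur: the Hopf algebra
${\bf r}(q)$ has $p-1$ of them. Let
\[
e=\frac1p(1+\alpha+\dots+\alpha^{p-1})\in H^* .
\]

\begin{lemma}\label{heis}
For all $i$ and $j$, the class of $W_i\otimes W_j$ lies in $peK$.
\end{lemma}

\begin{proof}
Put $V=W_i$. The maps $\sigma(h)=h\leftharpoonup\alpha$ and
$\rho(h)=\alpha\rightharpoonup h$ are commuting algebra automorphisms of
$H$ of order $p$. Since $\alpha\otimes V\simeq V\simeq V\otimes\alpha$,
there are linear bijections $\phi,\psi$ of $V$ with
\[
\phi(hv)=\sigma(h)\phi(v),\qquad \psi(hv)=\rho(h)\psi(v).
\]
By Schur's lemma we may assume that $\psi^p=\id$, and
$\phi\psi=c\,\psi\phi$ for a scalar $c$. Necessarily $c^p=1$.

The matrix coefficients of $V$ form a subcoalgebra $\End(V)^*$ of $H^*$.
Right multiplication by $\alpha$ preserves it, and acts on it as the
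transpose of conjugation by $\psi$. By the Nichols--Zoeller theorem this
subcoalgebra is free over $k[G]$. Hence $\Tr\psi\,\Tr\psi^{-1}=0$, and so
each $p$-th root of unity is an eigenvalue of $\psi$ of multiplicity
$\dim V/p$.

Let $X$ be any module with $\alpha\otimes X\simeq X$. Choose a linear
bijection $\phi'$ of $X$ with $\phi'(hx)=\sigma(h)\phi'(x)$. The operator
$C=\psi\otimes\phi'^{-1}$ on $V\otimes X$ is $H$-linear, because
$(\rho\otimes\sigma^{-1})\Delta=\Delta$. So $V\otimes X$ is the direct sum
of the generalized eigenspaces $Z_z$ of $C$, $z\in k^\times$, and these are
submodules. Write $X_z$ for the generalized eigenspaces of $\phi'$. Then
\begin{equation}\label{small}
\dim Z_z=\frac{\dim V}p\sum_{\zeta^p=1}\dim X_{\zeta/z}
\leq\frac{\dim V\dim X}p .
\end{equation}
The operator $D=\phi\otimes\id$ satisfies $D(hv)=\sigma(h)D(v)$ for
$v\in V\otimes X$, and $DC=c\,CD$. It therefore gives isomorphisms of
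modules
\begin{equation}\label{shift}
Z_z\simeq\alpha\otimes Z_{z/c}.
\end{equation}

Suppose that $c=1$. Let $V'$ be the simple module with $V'^*\simeq V$. It
is fixed by $\alpha$, so we may take $X=P(V')$. Then $P(k)$ is a direct
summand of $V\otimes X$, hence of some $Z_z$. By \eqref{shift}, all the
$P(\beta)$ with $\beta\in G$ are direct summands of this $Z_z$. So
$\dim Z_z\geq p\dim P(k)\geq p^2$. This contradicts \eqref{small}, because
$\dim V'\dim P(V')<p^3$.

Thus $c$ has order $p$. Now take $X=W_j$ and group the eigenvalues $z$
into cosets of $\langle c\rangle$. By \eqref{shift}, each coset contributes
an element of $(1+\alpha+\dots+\alpha^{p-1})K$ to the class of
$V\otimes W_j$.
\end{proof}

\begin{proposition}\label{central}
Either $H^*$ is pointed, or $H$ contains a central group-like element of
order $p$.
\end{proposition}

\begin{proof}
By Proposition \ref{nofree}, $m=0$. If $w=0$, then $H^*$ is pointed, so
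assume that $w\geq1$. In $H^*$, put
\[
T_0=e,\qquad T_j=W_j/p\quad(1\leq j\leq w),
\qquad B=\bigoplus_{j=0}^w\ZZ T_j .
\]
Then $eT_j=T_je=T_j$ and $d(T_j)=a_j$, where $a_0=1$.

We check that $B$ is a ring. Let $i,j\geq1$. Since $m=0$, Lemma \ref{heis}
gives
\[
W_iW_j=p\Bigl(n_0e+\sum_{l=1}^wn_lW_l\Bigr)
\]
with integers $n_l$, which are non-negative because the left side is the
class of a module. Taking dimensions, we find
$pa_ia_j=n_0+p\sum_{l\geq1}n_la_l$, so $p\mid n_0$. Therefore
\[
T_iT_j=\frac{n_0}{p}\,T_0+\sum_{l=1}^wn_lT_l .
\]
So $B$ is a ring with identity $e$ and non-negative structure constants.

By the Nichols--Zoeller theorem, $\Tr L_e=\dim eH^*=p^2$. By Lemma
\ref{trace}, $\Tr L_{T_j}\in p^2\ZZ$ for $j\geq1$. Hence Lemma \ref{local}
applies to $B$, with $M=p^2$.

Let $t_B$ be the trace of the left regular representation of $B$, and let
$j\geq1$. The coefficient of $T_l$ in $T_jT_l$ is at most $a_j$, and it is
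zero for $l=0$. So $t_B(T_j)<(w+1)a_j$. The two sides are congruent modulo
$p$ by Lemma \ref{local} (b), whence
\[
t_B(T_j)\leq(w+1)a_j-p .
\]
The class of the regular module is $p^2r$, where
$r=h_0T_0+\sum_{j\geq1}b_jT_j$. We have $d(r)=p$ and $rx=d(x)r$ for
$x\in B$, so $t_B(r)=p$. Consequently
\[
p\leq(w+1)h_0+\sum_{j=1}^wb_j\bigl((w+1)a_j-p\bigr)
=(w+1)p-p\sum_{j=1}^wb_j .
\]
This forces $b_j=1$ for all $j$. As $\dim W_j\leq\dim P(W_j)$, it follows
that $a_j=1$ and that $W_j$ is projective.

Now $d(T_j)=1$ for all $j$, so $\Gamma=\{T_0,\dots,T_w\}$ is closed under
multiplication. It is a group, because $W_j^*\otimes W_j$ has $k$ as a
composition factor. The equation $rT_1=r$ shows that $h_0=1$, and then
$|\Gamma|=p$ by \eqref{count}.

Give the one-dimensional modules degree $T_0$, and give $W_j$ degree
$T_j$. For every simple module $V$ we have $eV=(\dim V)\deg V$. Hence all
composition factors of a tensor product $V\otimes V'$ of simple modules
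have degree $\deg V\deg V'$. Each $W_j$ is projective and injective, so $H$
is a product of algebras $H_T$, $T\in\Gamma$, where the simple
$H_T$-modules are those of degree $T$.

Choose a non-trivial character $\chi$ of $\Gamma$. Let $z\in H$ be the
central element whose component in $H_T$ is the scalar $\chi(T)$. The
module $H_T\otimes H_{T'}$ has all its composition factors in degree $TT'$,
so $z$ acts on it by $\chi(T)\chi(T')$. Therefore $\Delta(z)=z\otimes z$,
and $z$ has order $p$.
\end{proof}

\subsection{The classification}
We need the following result of Garc\'\i a \cite[Cor. 2.3]{G}: if $H$ is
non-semisimple of dimension $p^3$, and neither $H$ nor $H^*$ is pointed,
then the only normal Hopf subalgebras of $H$ are $k$ and $H$.

\begin{theorem}\label{main}
Let $H$ be a Hopf algebra of dimension $p^3$. Then $H$ is semisimple, or
$H$ is pointed, or $H^*$ is pointed. Consequently $H$ is isomorphic to one
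of the Hopf algebras {\rm(a), \dots, (k)}.
\end{theorem}

\begin{proof}
Assume that $H$ is not semisimple. Then $\cS^2\neq\id$, so $\cS^4\neq\id$
by Corollary \ref{pivotal}. By \eqref{radford}, one of $G(H)$ and $G(H^*)$
is non-trivial. Passing to the dual if necessary, we may assume that
$|G(H^*)|$ is $p$ or $p^2$.

Suppose that $|G(H^*)|=p^2$. By Lemma \ref{divisible}, the one-dimensional
modules contribute $p^2\dim P(k)\geq p^3$ to the sum in \eqref{regular}.
There are then no other simple modules, and $H^*$ is pointed. (This case
is also covered by \cite[Prop. 3.3]{G}.)

Suppose that $|G(H^*)|=p$. By Proposition \ref{central}, either $H^*$ is
pointed or $H$ has a central, hence normal, Hopf subalgebra of dimension
$p$. In the second case, the result just quoted shows that $H$ or $H^*$ is
pointed.

The last assertion follows from the classifications in
\cite{Mk, AS, CD, SvO}.
\end{proof}

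\section{Quasitriangular Hopf algebras}

Let $(H,R)$ be a quasitriangular Hopf algebra such that $|G(H)|$ is odd.
Kauffman and Radford \cite[Thm. 2]{KR} proved that it has a ribbon element
if and only if $\cS^2$ has odd order. Theorem \ref{odd} therefore has the
following consequence.

\begin{corollary}\label{ribbon}
Every quasitriangular Hopf algebra of odd dimension is ribbon. In
particular, the Drinfel'd double of any Hopf algebra of odd dimension is
ribbon. \qed
\end{corollary}

We can now remove the third alternative from \cite[Thm. 4.9]{G}.

\begin{theorem}\label{qt}
A Hopf algebra of dimension $p^3$ admits a quasitriangular structure if
and only if it is a group algebra or is isomorphic to $\uq$ for some
primitive $p$-th root of unity $q$.
\end{theorem}

\begin{proof}
By \cite[Prop. 4.5]{G}, these are exactly the members of the list
(a), \dots, (k) that admit a quasitriangular structure. By Theorem
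\ref{main}, the list is complete.
\end{proof}

\begin{remark}
Theorem \ref{qt} can also be obtained without Section \ref{cube}. By
Corollary \ref{ribbon}, a quasitriangular Hopf algebra of dimension $p^3$
is ribbon, and the ribbon ones were determined in \cite[Cor. 4.10]{G}.
\end{remark}

\end{document}
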